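\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\PW}{\mathsf{Pathwidth}}
\newcommand{\Trees}{\mathsf{Trees}}

\title{\bf Pathwidth, shortest paths, and random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lee and Sidiropoulos proved that metrics on graphs of pathwidth $k$ embed into random trees of pathwidth at most $k$ with distortion $(4k)^{k^3+1}$. We give a short, self-contained proof of this theorem, with distortion $17^{k-1}$. It deletes a shortest path, embeds the rest by induction, and restores the path by tossing one independent coin per vertex. A separate argument lowers the distortion to $O(k)$, which is optimal up to a constant factor.
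\end{abstract}

\section{Introduction}

Each assignment of lengths $\len:E\to[0,\infty)$ to the edges of a finite graph $G=(V,E)$ turns $V$ into a pseudometric space, with the shortest-path distance $d_G$. We call the result a \emph{metric graph}. This paper is about how well such spaces can be approximated by trees, when the structure of $G$ is restricted but the lengths are arbitrary.

\medskip\noindent
{\bf Flows, cuts, and $L_1$.}
Write $c_1(\mathcal F)$ for the supremum, over all metric graphs in a family $\mathcal F$, of the least distortion of an embedding into $L_1$. This number is also the worst multi-commodity max-flow/min-cut gap in $\mathcal F$ \cite{LLR95,GNRS04}. Gupta, Newman, Rabinovich, and Sinclair \cite{GNRS04} conjectured that it is finite whenever $\mathcal F$ excludes a minor. Lee and Sidiropoulos \cite{LS13} settled the case in which the excluded minor is a tree, by means of random embeddings.

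\subsection{Random embeddings into trees}

A \emph{stochastic $D$-embedding} of a metric graph $G$ into a family $\mathcal G$ is a random metric graph $T\in\mathcal G$, together with a random map $f:V(G)\to V(T)$, such that for all $u,v\in V(G)$,
\[
d_T(f(u),f(v))\ge d_G(u,v)\ \text{ always},\qquad\text{and}\qquad
\E\,[d_T(f(u),f(v))]\le D\cdot d_G(u,v).
\]
The notation $\mathcal F\overset{D}{\rightsquigarrow}\mathcal G$ means that every metric graph in $\mathcal F$ has such an embedding. Tree metrics embed isometrically into $L_1$, so $\mathcal F\overset{D}{\rightsquigarrow}\Trees$ implies $c_1(\mathcal F)\le D$.

Let $\PW(k)$ be the family of graphs of pathwidth at most $k$. The main theorem of \cite{LS13} states that
\begin{equation}\label{eq:LS}
\PW(k)\overset{D}{\rightsquigarrow}\Trees\cap\PW(k)\qquad\text{for some } D\le (4k)^{k^3+1}.
\end{equation}
Its proof sweeps along a path decomposition while maintaining a clique with trees attached. It selects the edges to keep using random thresholds and a system of ranks, shows that ranks are $O(k^2)$, and solves a recursion for the worst conditional stretch at each rank. As noted there, the diamond graphs of \cite{GNRS04} force $D=\Omega(k)$.

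Later work reached $L_1$ without passing through trees. Abraham, Filtser, Gupta, and Neiman \cite{AFGN22} showed that $c_1(\PW(k))=O(\sqrt k)$, and a recent preprint \cite{OAI26} announces that $c_1$ is finite for bounded treewidth. Neither result gives embeddings into trees, and for treewidth $2$ none with bounded distortion exist \cite{GNRS04}. For $k$-outerplanar graphs, Chekuri et al.\ \cite{CGNRS06} gave embeddings into trees with distortion $2^{O(k)}$, recently improved to $k^{O(1)}$ by Chang et al.\ \cite{CCELV26}. We know of no earlier proof of \eqref{eq:LS} other than the original one, and of no earlier improvement to its bound.

\subsection{Results and techniques}

Our main contribution is a short proof of the following statement. It contains \eqref{eq:LS}, because $17^{k-1}\le(4k)^{k^3+1}$ for all $k\ge1$.

\begin{theorem}\label{thm:main}
For every $k\ge1$, we have $\PW(k)\overset{D}{\rightsquigarrow}\Trees\cap\PW(k)$ with $D=17^{k-1}$. The random tree can be taken to have the same vertex set as the graph, with $f$ the identity.
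\end{theorem}

Graphs that exclude a fixed tree as a minor have bounded pathwidth \cite{RS83}, so the application in \cite{LS13} follows as well.

\begin{corollary}
If a minor-closed family $\mathcal F$ omits some tree, then $c_1(\mathcal F)<\infty$.
\end{corollary}

To prove Theorem \ref{thm:main}, we delete a shortest path $P$ that meets every bag of a path decomposition. This lowers the pathwidth, so by induction the remainder can be replaced by a rooted forest. Each vertex of the forest then decides independently whether to keep the edge to its parent or to jump directly to $P$. If that edge has length $\ell$ and the vertex is at distance $h$ from $P$, it jumps with probability $2\ell/(h+2\ell)$. Jumps are frequent enough to keep the vertex within expected distance $3h$ of $P$, and rare enough to stretch the edge by at most $17$ in expectation. Each of these two facts is a one-line computation. The whole proof consists of two elementary facts about pathwidth (Section \ref{sec:prelim}) and the argument of Section \ref{sec:main}.

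In Section \ref{sec:linear} we supplement this with a somewhat longer argument that determines the order of the best distortion. It is not needed for Theorem \ref{thm:main}.

\begin{theorem}\label{thm:linear}
For every $k\ge1$, we have $\PW(k)\overset{D}{\rightsquigarrow}\Trees\cap\PW(k)$ with $D=208k+1$.
\end{theorem}

\medskip\noindent
{\bf Sources of the ideas.}
The observation that deleting a shortest path lowers the pathwidth is from \cite{AFGN22}. Removing one layer, embedding the rest into a forest, and cutting up that forest to reattach it is the scheme used for $k$-outerplanar graphs in \cite{CGNRS06}. Our Lemma \ref{lem:rewire} is close in spirit to the peeling lemma of \cite{LS09}, which detaches a graph from a given subset by means of random partitions. What we add is the rule of independent jumps, which needs neither partitions nor distance scales. Deleting an edge with probability roughly proportional to its length goes back to Karp \cite{Karp89}, and an inflated version of that rule appears in \cite{LS13}. Adding shortcuts to a tree to control the distance to a root is familiar from \cite{KRY95}.

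Section \ref{sec:linear} uses the recursive shortest-path decomposition of \cite{AFGN22} and the same two coordinates: distance to a path, and distance from its endpoint. Randomly shifted scales are standard \cite{FRT04}. Sidiropoulos \cite{Sid10} used random scales and shifts to embed a union of shortest paths with a common endpoint into trees.

\subsection{Preliminaries}\label{sec:prelim}

\noindent
{\bf Graphs and metrics.}
Subgraphs inherit their edge lengths, and $G-P$ is the graph obtained by deleting the vertices of $P$. A graph whose vertices lie in $V(G)$ is \emph{dominating} if each of its edges $xy$ has length at least $d_G(x,y)$. By the triangle inequality, all its distances are then at least those of $G$. To verify the upper bound in a stochastic $D$-embedding, it is enough to show that $\E\,[d_T(f(u),f(v))]\le D\cdot\len(uv)$ for every edge $uv$ of $G$, and then sum along shortest paths.

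We assume that $G$ is connected. If infinite distances are allowed, as in \cite{LS13}, one embeds the components separately and chains the trees together by edges of infinite length. Joining the last bag of each tree to the first bag of the next keeps the pathwidth at most $k$.

\medskip\noindent
{\bf Pathwidth.}
A \emph{path decomposition} of $G$ is a sequence of vertex sets, called \emph{bags}, such that each edge lies in some bag and the bags containing any given vertex form a nonempty interval. The \emph{pathwidth} of $G$ is at most $k$ if there is such a sequence whose bags have size at most $k+1$. A connected graph of pathwidth $0$ is a single vertex, and a connected graph of pathwidth $1$ is a tree.

\begin{lemma}[\cite{AFGN22}]\label{lem:delete}
A connected metric graph $G$ of pathwidth at most $k\ge1$ contains a shortest path $P$ such that $G-P$ has pathwidth at most $k-1$.
\end{lemma}

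\begin{proof}
Take a path decomposition with nonempty bags of size at most $k+1$. Let $P$ be a shortest path from a vertex of the first bag to a vertex of the last. Adjacent vertices share a bag, so the bags meeting $P$ form an interval, which must be the whole sequence. Deleting $P$ therefore shrinks every bag.
\end{proof}

\begin{lemma}\label{lem:attach}
Let $k\ge1$, and let $T$ be obtained from a path by attaching disjoint trees of pathwidth at most $k-1$, each by a single edge. Then $T$ has pathwidth at most $k$.
\end{lemma}

\begin{proof}
Let the path be $p_1,\dots,p_m$. For each $i$, take a path decomposition, with bags of size at most $k$, of the forest attached to $p_i$ (one empty bag if nothing is attached). Add $p_i$ to all of its bags. Concatenate these sequences, inserting the bag $\{p_i,p_{i+1}\}$ between the $i$th and the next.
\end{proof}

\section{Embedding pathwidth-$k$ graphs into trees}\label{sec:main}

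The following lemma puts a deleted shortest path back. It makes no assumption about pathwidth.

\begin{lemma}\label{lem:rewire}
Let $P$ be a shortest path in a connected metric graph $G=(V,E)$, and let $F$ be a dominating forest with vertex set $V\setminus V(P)$. There is a random dominating tree $T$ on $V$ with the following properties.
\begin{enumerate}
\item[(i)] $T$ is obtained from $P$ by attaching disjoint subtrees of $F$, each by a single edge.
\item[(ii)] $\E\,[d_T(u,v)]\le 7\,d_G(u,v)$ whenever $v\in V(P)$.
\item[(iii)] $\E\,[d_T(u,v)]\le 17\,d_F(u,v)$ whenever $u$ and $v$ lie in the same component of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h(x)=d_G(x,P)$, and root each component of $F$ arbitrarily. We build $T$ by adding to $P$ one edge for each vertex $x$ of $F$. Either $x$ keeps the edge to its parent, or it \emph{jumps}, which means that it is joined to a nearest vertex of $P$ by an edge of length $h(x)$. Roots always jump. Every other vertex $x$, whose parent edge has length $\ell$, jumps independently with probability
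\[
p=\frac{2\ell}{h(x)+2\ell}\qquad(\text{take $p=1$ if } h(x)=\ell=0).
\]
Following the chosen edges from any vertex leads to $P$, so $T$ is a dominating tree satisfying (i).

Let $x^*$ be the vertex at which the path in $T$ from $x$ first meets $P$, and let $a(x)=d_T(x,x^*)$. Since $P$ is a shortest path and $T$ is dominating, we have $d_T(x^*,y^*)=d_G(x^*,y^*)\le a(x)+d_G(x,y)+a(y)$. Hence
\begin{equation}\label{eq:detour}
d_T(x,y)\le d_G(x,y)+2a(x)+2a(y)\qquad\text{for all }x,y\in V.
\end{equation}

We claim that
\begin{equation}\label{eq:height}
\E\,[a(x)]\le 3h(x)\qquad\text{for all }x\in V.
\end{equation}
On $P$ and at the roots, $a(x)=h(x)$. Proceeding down the forest, let $x$ have parent $y$, let $\ell$ and $p$ be as above, and write $h=h(x)$. Then $h(y)\le h+\ell$, because $F$ is dominating. Also, $a(y)$ depends only on the choices of $y$ and its ancestors, so it is independent of the choice of $x$. Using the claim for $y$ and the identity $2\ell(1-p)=ph$, we get
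\[
\E\,[a(x)]=ph+(1-p)\bigl(\ell+\E\,[a(y)]\bigr)\le ph+(1-p)(3h+4\ell)=3h.
\]
This proves \eqref{eq:height}. If $v\in V(P)$, then $a(v)=0$ and $h(u)\le d_G(u,v)$, so \eqref{eq:detour} and \eqref{eq:height} give (ii).

By the triangle inequality, it is enough to prove (iii) for a vertex $x$ and its parent $y$. If $x$ does not jump, then $d_T(x,y)=\ell$. Conditioned on $x$ jumping, $a(x)=h$, and the expectation of $a(y)$ is still at most $3(h+\ell)$. Thus \eqref{eq:detour} yields
\[
\E\,[d_T(x,y)]\le \ell+p\bigl(2h+6(h+\ell)\bigr)\le \ell+8p\,(h+2\ell)=17\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on $k$. If $k=1$, then $G$ is a tree and we take $T=G$.

For $k\ge2$, let $P$ be given by Lemma \ref{lem:delete}. Apply the induction hypothesis to each component $H$ of $G-P$, with its own metric $d_H\ge d_G$. The union of the resulting trees is a random dominating forest $F$ on $V\setminus V(P)$, of pathwidth at most $k-1$. It satisfies $\E\,[d_F(u,v)]\le17^{k-2}\,\len(uv)$ for every edge $uv$ of $G-P$.

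Given $F$, let $T$ be the dominating tree of Lemma \ref{lem:rewire}. By (i) and Lemma \ref{lem:attach}, its pathwidth is at most $k$. Consider an edge $uv$ of $G$. If it has an endpoint on $P$, then (ii) gives $\E\,[d_T(u,v)]\le7\,\len(uv)$. Otherwise (iii) gives
\[
\E\,[d_T(u,v)]\le17\,\E\,[d_F(u,v)]\le17^{k-1}\,\len(uv).\qedhere
\]
\end{proof}

\section{Distortion linear in $k$}\label{sec:linear}

The induction above loses a constant factor for each deleted path. To prove Theorem \ref{thm:linear}, we handle all the paths at once, so that the losses add. The host tree is fixed and contains many copies of each vertex, and only the choice of a copy is random.

\medskip\noindent
{\bf The host tree.}
Apply Lemma \ref{lem:delete} recursively. The only \emph{piece} of level $0$ is $G$. A piece $H$ of level $j<k$ has pathwidth at most $k-j$. We let $P_H$ be the shortest path of $H$ given by the lemma, and the components of $H-P_H$ are pieces of level $j+1$. A piece $H$ of level $k$ is a single vertex, and we set $P_H=H$.

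Let $V_j$ be the set of vertices on the paths of level at most $j$. Thus $V_k=V$, and for $j\ge1$ the pieces of level $j$ are the components of $G-V_{j-1}$. For $v\in V(H)$, let $\pi_H(v)$ be a vertex of $P_H$ nearest to $v$ in $d_H$, and let $\phi_H(v)$ be the $d_H$-distance to $v$ from the first vertex of $P_H$. Note that $\phi_H$ is $1$-Lipschitz on $H$, and that $d_H(x,y)=|\phi_H(x)-\phi_H(y)|$ for $x,y$ on $P_H$.

Define a tree $T_H$ for each piece, starting from the deepest level. Begin with a copy of $P_H$, called the \emph{spine}. For every piece $K\subsetneq H$ and every vertex $y$ of $P_K$, add a fresh copy of $T_K$. Join the vertex $y$ of its spine to the vertex $\pi_H(y)$ of the spine of $T_H$, by an edge of length $d_H(y,\pi_H(y))$. We say that this copy of $T_K$ is \emph{entered at $y$}.

Let $T=T_G$. By Lemma \ref{lem:attach} and induction, $T$ has pathwidth at most $k$. Each vertex of $T$ is a copy of a vertex of $G$, and each edge of $T$ is at least as long as the $d_G$-distance between the originals of its ends. So the same inequality holds for all distances in $T$.

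\medskip\noindent
{\bf The random map.}
Choose $\theta,\sigma\in[0,1)$ uniformly and independently. For $b>0$, let $\langle b\rangle$ be $b$ rounded up to the set $\{2^{\theta+i}:i\in\mathbb Z\}$, and put $\langle0\rangle=0$. For $r>0$, let $[b]_r$ be the point of $r(\sigma+\mathbb Z)$ nearest to $b$, with ties rounded up. Both roundings are monotone in $b$, and their means are $b/\ln2$ and $b$, respectively. Hence, for $b,c\ge0$ and fixed $r>0$,
\begin{equation}\label{eq:round}
\E_\theta\bigl|\langle b\rangle-\langle c\rangle\bigr|=\frac{|b-c|}{\ln2},
\qquad
\E_\sigma\bigl|[b]_r-[c]_r\bigr|=|b-c|.
\end{equation}

Set $r_j(v)=\langle d_G(v,V_j)\rangle$, so that $r_0(v)\ge\dots\ge r_k(v)=0$. Level $0$ is \emph{active} for every $v$. A level $j\ge1$ is active for $v$ if $r_j(v)<r_{j-1}(v)$, in which case $r_j(v)\le r_{j-1}(v)/2$. When $j\ge1$ is active, $v$ is strictly closer to $V_j$ than to $V_{j-1}$, so a shortest path from $v$ to $V_j$ avoids $V_{j-1}$. Thus at every active level $j$, the vertex $v$ lies in a piece $H$ of level $j$, and
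\begin{equation}\label{eq:near}
d_H(v,\pi_H(v))\le r_j(v).
\end{equation}

For an active level $j\ge1$ with piece $H$, write $r=r_{j-1}(v)$ and define $t_j(v)=[\phi_H(v)]_r$. Let $y_j(v)$ be the first vertex of $P_H$ whose $\phi_H$-value is nearest to $t_j(v)$. By \eqref{eq:near}, the $\phi_H$-value of $\pi_H(v)$ is within $r/2+r/2$ of $t_j(v)$. The value at $y_j(v)$ is at least as close, so
\begin{equation}\label{eq:entry}
d_H\bigl(y_j(v),\pi_H(v)\bigr)\le 2\,r_{j-1}(v).
\end{equation}

The \emph{route} of $v$ is a sequence of spines in $T$, one for each active level. It starts with the spine of $T_G$. For each later active level $j$, in increasing order, it passes from the current spine to the spine of the attached tree that is entered at $y_j(v)$. On the spine for an active level $j$ with piece $H$, let $z_j(v)$ be the copy of $\pi_H(v)$.

Finally, set $f(v)=z_j(v)$ for the last active level $j$. At that level $r_j(v)=r_k(v)=0$, so by \eqref{eq:near}, $f(v)$ is a copy of a vertex at distance $0$ from $v$. Therefore $f$ never contracts distances. The next two lemmas control its expansion.

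\begin{lemma}\label{lem:tail}
If $j$ is active for $v$, then $d_T(f(v),z_j(v))\le25\,r_j(v)$.
\end{lemma}

\begin{proof}
Let $i<i'$ be consecutive active levels, with pieces $H\supsetneq K$. Write $r=r_i(v)=r_{i'-1}(v)$ and $y=y_{i'}(v)$. Since $d_H\le d_K$ on $K$, going from $y$ through $\pi_K(v)$ and $v$ and using \eqref{eq:near} and \eqref{eq:entry} gives
\[
d_H(y,\pi_H(v))\le 2r+r/2+r=3.5\,r.
\]
Hence $d_H(y,\pi_H(y))\le3.5\,r$ and $d_H(\pi_H(y),\pi_H(v))\le7r$. The path in $T$ from $z_{i'}(v)$ to $z_i(v)$ follows one spine to $y$, crosses to $\pi_H(y)$, and follows the other spine. Its length is at most $2r+3.5r+7r=12.5\,r_i(v)$. Now sum over the active levels $i\ge j$, along which $r_i(v)$ drops by a factor of at least $2$ at each step.
\end{proof}

Fix an edge $uv$ of $G$. Consider the last spine common to the routes of $u$ and $v$. Let $j$ be its level and $H$ its piece, and put $R=\max\{r_j(u),r_j(v)\}$. As $H$ is an induced subgraph, it contains the edge $uv$. So \eqref{eq:near} gives $d_T(z_j(u),z_j(v))\le\len(uv)+2R$, and by Lemma \ref{lem:tail},
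\begin{equation}\label{eq:split}
d_T(f(u),f(v))\le\len(uv)+52R.
\end{equation}

\begin{lemma}\label{lem:R}
$\E\,[R]\le4k\cdot\len(uv)$.
\end{lemma}

\begin{proof}
If a level $i\ge1$ is active for both $u$ and $v$, then these adjacent vertices lie in the same piece of level $i$. If moreover $r_{i-1}(u)=r_{i-1}(v)$, put $\Delta_i=|t_i(u)-t_i(v)|$. In all other cases put $\Delta_i=0$. We claim that
\begin{equation}\label{eq:charge}
R\le2\sum_{i=0}^{k-1}|r_i(u)-r_i(v)|+\sum_{i=1}^k\Delta_i.
\end{equation}
We may assume $R>0$. If $r_j(u)\ne r_j(v)$, these two numbers differ by at least $R/2$, and \eqref{eq:charge} holds. Otherwise both equal $R$. Let $i>j$ be the first level that is active for at least one of $u$ and $v$; it exists because $r_k=0$. Then $r_{i-1}(u)=r_{i-1}(v)=R$. If $i$ is active for only one of them, then $|r_i(u)-r_i(v)|\ge R/2$. If it is active for both, then $y_i(u)\ne y_i(v)$, since the routes share no further spine. So $t_i(u)$ and $t_i(v)$ are distinct points of $R(\sigma+\mathbb Z)$, and $\Delta_i\ge R$. This proves \eqref{eq:charge}.

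By \eqref{eq:round}, $\E\,|r_i(u)-r_i(v)|\le\len(uv)/\ln2$. The numbers $r_i(\cdot)$, and with them the active levels, depend only on $\theta$. Conditioning on $\theta$ and using \eqref{eq:round} again, we get $\E\,[\Delta_i]\le\len(uv)$. The lemma follows because $2/\ln2+1<4$.
\end{proof}

By \eqref{eq:split} and Lemma \ref{lem:R}, every edge satisfies $\E\,[d_T(f(u),f(v))]\le(208k+1)\,\len(uv)$. This completes the proof of Theorem \ref{thm:linear}.

\end{document}
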